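\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\def\L{\Lambda}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rad}{Rad}

\title[Approximate lattices in locally compact groups]{Approximate lattices in locally compact groups:\\ arithmeticity, solubility and simple groups}
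\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem for the approximate lattices of an arbitrary second countable locally compact group. Up to commensurability, each of them is an extension of an arithmetic model set by an approximate lattice of a group that has an open soluble subgroup. The ambient group is not assumed to be linear, amenable or compactly generated.

It follows that the simple algebraic groups over local fields of characteristic zero are the only non-discrete compactly generated simple groups with an approximate lattice that is not covered by finitely many cosets of a proper closed subgroup. It also follows that Neretin's groups contain no approximate lattice. In the other direction, we construct a uniform approximate lattice in the automorphism group of a regular tree that is not commensurable with any model set. The main step is a theorem of Auslander type that holds for all discrete approximate subgroups of all second countable locally compact groups.
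\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Following Tao \cite{Tao}, a subset $\L$ of a group is called an \emph{approximate subgroup} if $e\in\L=\L^{-1}$ and finitely many left-translates of $\L$ cover $\L^2$. Two approximate subgroups are \emph{commensurable} if each is covered by finitely many left-translates of the other. By work of Hrushovski \cite{Hr12} and Breuillard--Green--Tao \cite{BGT}, finite approximate subgroups of arbitrary groups are built from finite subgroups and nilpotent pieces. So the only approximate subgroups that are far from being subgroups come from a very restricted class of groups, and this is true whatever the ambient group. The purpose of this paper is to prove a statement of the same kind for approximate lattices.

An approximate subgroup $\L$ of a locally compact group $G$ is \emph{uniformly discrete} if $e$ is isolated in $\L^2$. It is an \emph{approximate lattice} if in addition $G=\L\mathcal F$ for a Borel set $\mathcal F$ of finite left Haar measure, and it is \emph{uniform} if $\mathcal F$ can be taken compact \cite{BH,Hr20}. The basic examples come from \emph{cut-and-project schemes}. These are the triples $(G,H,\Gamma)$ in which $\Gamma$ is a lattice of $G\times H$ that projects injectively to $G$ and densely to $H$. Each symmetric relatively compact neighbourhood $W$ of the identity in $H$ gives a \emph{model set}, the projection of $\Gamma\cap(G\times W)$ to $G$, and model sets are approximate lattices.

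Meyer \cite{Meyer} proved that the approximate lattices of abelian groups are commensurable with model sets. Bj\"orklund and Hartnick \cite[Problem 1]{BH} asked what happens in other locally compact groups. Meyer's theorem was extended to amenable groups by Machado \cite{Ma20}. Hrushovski \cite{Hr20} proved that approximate lattices of semi-simple algebraic groups are commensurable with products of lattices and arithmetic model sets, and he found an approximate lattice that is not commensurable with a model set. Machado \cite{Ma23a} then described all approximate lattices in linear algebraic groups over local fields of characteristic zero. For a general ambient group one knows that an approximate lattice whose hull carries a proper invariant probability measure is commensurable with a model set \cite{Ma23b}. This leaves open which approximate lattices occur. In particular, the many non-linear simple locally compact groups might contain approximate lattices of entirely new kinds.

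Our main theorem says that every approximate lattice is governed by arithmetic groups and soluble groups. To state it we need some notation. For $1\le i\le r$, where $r\geq0$, let $\bG_i$ be an absolutely simple adjoint matrix group over a number field $k_i$ with ring of integers $\cO_i$. Put $\bG(k):=\prod_i\bG_i(k_i)$ and $\bG(\cO):=\prod_i\bG_i(\cO_i)$. A \emph{place} is an element of the disjoint union of the sets of places of the $k_i$. If $v$ is a place of $k_i$, we write $G_v$ for the group of points of $\bG_i$ over the completion at $v$, and $G_v^+$ for the subgroup generated by its unipotent elements. When $G_v$ is non-compact, $G_v^+$ is a simple open subgroup of finite index.

\begin{definition}\label{Definition: arithmetic}
A cut-and-project scheme $(D,S,\Delta)$ is \emph{arithmetic} if there are groups $\bG_i$ as above, and a set $\cW$ of archimedean places at which they are non-compact, such that:
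\begin{enumerate}
\item $\Delta$ is a subgroup of $\bG(k)$ containing a finite index subgroup of $\bG(\cO)$;
\item $S=\prod_{v\in\cW}G_v^+$;
\item $D$ is the closure of $\Delta$ in the restricted product $\prod'_{v\in\cV}G_v$, where $\cV$ is the set of places outside $\cW$ at which $\Delta$ is unbounded, and $D$ contains $G_v^+$ for all $v\in\cV$.
\end{enumerate}
The model sets of such a scheme are called \emph{arithmetic model sets}.
\end{definition}

A typical arithmetic model set consists of the elements of $\mathrm{PSL}_2(\Z[\sqrt2])$ whose Galois conjugate has norm at most $10$.

\begin{theorem}[Structure of approximate lattices]\label{Theorem: main}
Let $\L$ be an approximate lattice in a second countable locally compact group $G$. There are a closed subgroup $L\subset G$ of finite co-volume, an approximate lattice $\L'\subset\L^2\cap L$ commensurable with $\L$, and closed normal subgroups $R\subset N$ of $L$ with $N/R$ compact, such that:
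\begin{enumerate}
\item there are an arithmetic cut-and-project scheme $(D,S,\Delta)$ and an isomorphism $L/N\simeq D$ under which the image of $\L'$ is commensurable with the model sets of the scheme;
\item $\L'^2\cap N=\L'^2\cap R$ is an approximate lattice in $R$, and $R$ has an open subgroup that is the closure of a polycyclic group;
\item $L$ has closed normal subgroups $Q\subset R_1\subset R$ such that $R_1$ is open in $R$, the group $R_1/Q$ is soluble, and $Q$ is topologically generated by a closed discrete subset that is invariant under conjugation by $L$.
\end{enumerate}
If $R$ is discrete, then $\L$ is commensurable with a model set. If moreover $D$ is trivial, then $\L$ is commensurable with a lattice.
\end{theorem}

One may think of Theorem \ref{Theorem: main} as a Levi decomposition. The group $R$ is the radical, and it is soluble locally rather than globally. This is the most one can ask for, since $R=L=\L$ is a possible outcome when $\L$ is a lattice. The quotient $L/N$ is the semi-simple part. It is an algebraic group over a ring of ad\`eles, although no algebraic structure was given on $G$. If $L$ is compactly generated, then $\cV$ is finite and $L/N$ has finite index in $\prod_{v\in\cV}G_v$. This is the case, for instance, when $\L$ is uniform and $G$ is compactly generated. Part (2) is a version for general groups of the theorem of Auslander--Mostow type in \cite[Cor. 1.10]{Ma20}, where $G$ is assumed to be an extension of a semi-simple algebraic group by an amenable group.

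The consequences are sharpest for simple groups. Let us say that $\L$ \emph{fills} $G$ if it is not covered by finitely many cosets of a proper closed subgroup. A lattice never fills a non-discrete group.

\begin{theorem}[Approximate lattices in simple groups]\label{Theorem: simple}
Let $G$ be a non-discrete, compactly generated, topologically simple, second countable locally compact group. The following are equivalent:
\begin{enumerate}
\item some approximate lattice fills $G$;
\item $G\simeq\bG(\mathbb K)^+$ for an isotropic absolutely simple adjoint group $\bG$ over a local field $\mathbb K$ of characteristic zero.
\end{enumerate}
Every approximate lattice that fills $G$ is commensurable with an arithmetic model set.
\end{theorem}

Neretin's groups of almost automorphisms of regular trees were the first compactly generated simple groups shown to have no lattice \cite{BCGM}. Together with a theorem of Zheng \cite{Zheng}, Theorem \ref{Theorem: simple} gives more.

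\begin{corollary}\label{Corollary: Neretin}
Neretin's groups contain no approximate lattice.
\end{corollary}

The subgroups $L$ and $R$ cannot be dispensed with, even when $G$ is simple. The counter-examples to Meyer's theorem in \cite{Hr20,Ma23a} lie in groups with a large abelian normal subgroup. The next result shows that they also occur in the closest non-linear relatives of $\mathrm{PSL}_2(\mathbb Q_p)$.

\begin{theorem}\label{Theorem: tree}
Let $T$ be the $14$-regular tree. The group $\Aut(T)$ and its simple subgroup of index $2$ contain uniform approximate lattices that are not commensurable with any model set.
\end{theorem}

The subgroup $R$ is constructed in the following theorem, which makes no assumption on the co-volume.

\begin{theorem}[Auslander-type theorem in locally compact groups]\label{Theorem: discrete}
Let $\L$ be a uniformly discrete approximate subgroup of a second countable locally compact group $G$. There are a subgroup $\Gamma\subset\langle\L\rangle$, a connected centre-free semi-simple Lie group $S$ without compact factors, and a homomorphism $\rho:\Gamma\to S$, such that $\L':=\L^2\cap\Gamma$ is commensurable with $\L$ and $\rho(\L')$ is relatively compact. Moreover, if $L$ and $R$ denote the closures in $G$ of $\Gamma$ and $\ker\rho$, then:
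\begin{enumerate}
\item $\Delta:=\{(\gamma R,\rho(\gamma)):\gamma\in\Gamma\}$ is a discrete subgroup of $L/R\times S$, and its projections to both factors are injective with dense image;
\item $R$ has an open subgroup that is the closure of a polycyclic group;
\item $L$ has closed normal subgroups $Q\subset R_1\subset R$ as in part (3) of Theorem \ref{Theorem: main}.
\end{enumerate}
\end{theorem}

The starting point of the proof is Hrushovski's quasi-model theorem \cite{Hr20}. It gives a map from $\Gamma$ to a Lie group that is a homomorphism up to a bounded error. We then let the two groups exchange roles. The elements of $\Gamma$ that are close to the identity in $G$ are spread out discretely in the Lie group, and we use this to obtain information about $G$. An invariant mean shows that no two elements close to the identity in $G\times S$ generate a free group. The strong Tits alternative \cite{Br} then produces $R$. This use of amenability goes back to Carri\`ere--Ghys \cite{CG} and Breuillard--Gelander \cite{BG}, and to \cite[\S5--6]{Ma20} for approximate subgroups. The new point is that it works for the graph of a quasi-model over an arbitrary ambient group. After dividing by $R$ we are left with a true lattice in a product. There we follow the method of Caprace--Monod \cite{CM} and Bader--Furman--Sauer \cite{BFS}, which rests on Margulis' commensurator theorem. We give a full proof of the statement that we need.

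We do not settle the case of infinite co-volume, even in Lie groups.

\begin{question}
Let $G$ be a connected centre-free simple Lie group. Is every uniformly discrete approximate subgroup that fills $G$ an approximate lattice?
\end{question}

Here Theorem \ref{Theorem: discrete} gives $L=G$ and $R=\{e\}$. So $\L'$ is contained in a set obtained by cutting and projecting a discrete subgroup of $G\times S$ with dense projections. Whether all such subgroups are lattices is an open problem connected with questions of Greenberg, Shalom and Benoist, see \cite[\S3]{BFMvL}.

\subsection*{Structure of the paper}
Section \ref{Section: Preliminaries} contains the facts about approximate lattices and quasi-models that we use. Theorem \ref{Theorem: discrete} is proved in Section \ref{Section: solubility}. In Section \ref{Section: arithmeticity} we study lattices in products and deduce Theorem \ref{Theorem: main}. Section \ref{Section: simple} deals with simple groups and proves Theorem \ref{Theorem: simple}, Corollary \ref{Corollary: Neretin} and Theorem \ref{Theorem: tree}.

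\section{Preliminaries}\label{Section: Preliminaries}

\subsection{Approximate subgroups and commensurability}
We use the following facts without further mention, see \cite[\S2.1]{Ma20}. Let $\L$ be an approximate subgroup of a group $G$ and let $\Gamma$ be a subgroup of $G$. All the powers $\L^n$ are commensurable with $\L$. The set $\L^2\cap\Gamma$ is an approximate subgroup, and its commensurability class depends only on that of $\L$. It is commensurable with $\L$ if finitely many cosets of $\Gamma$ cover $\L$. If $G$ is locally compact and $\L$ is uniformly discrete, then any set covered by finitely many translates of $\L$ is \emph{locally finite}, which means that it meets each compact set in a finite set.

We also use the Gleason--Yamabe theorem \cite{MZ} in the following form. For every neighbourhood $U$ of the identity in a locally compact group, there are an open subgroup $O$ and a compact normal subgroup $C$ of $O$ such that $C\subset U$ and $O/C$ is a connected Lie group.

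\subsection{Approximate lattices and closed subgroups}
In this subsection $G$ is a second countable locally compact group and $\mu_G$ is a left Haar measure. The results are known \cite[App. A]{Hr20}, \cite[\S6]{Ma20}, \cite{Ma23a}. We recall the short proofs because we need them for arbitrary closed subgroups. Call a Borel set $B\subset G$ \emph{$\L$-separated} if the sets $\lambda B$, $\lambda\in\L$, are pairwise disjoint. When $\L$ is uniformly discrete, all right-translates of a small enough neighbourhood of the identity are $\L$-separated.

\begin{lemma}\label{Lemma: packing}
A uniformly discrete approximate subgroup $\L\subset G$ is an approximate lattice if and only if the measures of the $\L$-separated sets are bounded.
\end{lemma}

\begin{proof}
Suppose that $G=\L\mathcal F$ and that $B$ is $\L$-separated. Write $B$ as a disjoint union of Borel sets $B_\lambda\subset\lambda\mathcal F$. The sets $\lambda^{-1}B_\lambda$ are pairwise disjoint subsets of $\mathcal F$, so $\mu_G(B)\le\mu_G(\mathcal F)$.

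Conversely, cover $G$ by $\L$-separated open sets $U_1,U_2,\dots$ and put $B_n:=U_n\setminus\L^2(B_1\cup\dots\cup B_{n-1})$. The union $B$ of the $B_n$ is $\L$-separated and $G=\L^2B$. Choose a finite set $F$ with $\L^2\subset\L F$. Then $\mathcal F:=FB$ has finite measure and $G=\L\mathcal F$.
\end{proof}

\begin{lemma}\label{Lemma: heredity}
Let $\L$ be an approximate lattice in $G$.
\begin{enumerate}
\item The group $G$ is unimodular, and every approximate subgroup commensurable with $\L$ is an approximate lattice.
\item A closed subgroup $L$ that contains $\L$ has finite co-volume in $G$, and $\L$ is an approximate lattice in $L$.
\item A uniformly discrete approximate subgroup $\Xi$ that contains $\L$ is commensurable with $\L$.
\item Let $N$ be a closed normal subgroup and let $p:G\to G/N$ be the projection. If $p(\L)$ is uniformly discrete, then $\L^2\cap N$ and $p(\L)$ are approximate lattices in $N$ and $G/N$.
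\end{enumerate}
\end{lemma}

\begin{proof}
(1) Right-translates of separated sets are separated. By Lemma \ref{Lemma: packing} the modular function is bounded, hence trivial. The second assertion follows from the definition.

(2) Choose a Borel set $Z$ of representatives of $L\backslash G$ that is a countable union of relatively compact sets. By uniqueness of Haar measure there is $m\in(0,\infty]$ such that $\mu_G(BZ)=m\,\mu_L(B)$ for all Borel sets $B\subset L$. If $B$ is $\L$-separated, so is $BZ$. Hence $m<\infty$, and $\L$ is an approximate lattice in $L$. By (1) both $L$ and $G$ are unimodular. So $L\backslash G$ has an invariant measure, and its total mass is $m$.

(3) Let $X\subset\Xi$ be maximal such that the sets $\L x$, $x\in X$, are pairwise disjoint. Then $\Xi\subset\L^2X$. Take an open neighbourhood $U$ of $e$ with $UU^{-1}\cap\Xi^4=\{e\}$. The set $XU$ is $\L$-separated and has measure $|X|\mu_G(U)$. So $X$ is finite.

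(4) Define a continuous homomorphism $\chi:G\to\R_{>0}$ by $\mu_N(gBg^{-1})=\chi(g)\mu_N(B)$, and let $s:G/N\to G$ be a Borel section. If $B\subset N$ is $(\L^2\cap N)$-separated and $Z\subset G/N$ is $p(\L)$-separated, then $Bs(Z)$ is $\L$-separated. Its measure is
\begin{equation}\label{Eq: Weil}
\mu_N(B)\int_Z\chi(s(z))^{-1}\,d\mu_{G/N}(z).
\end{equation}
Fixing $Z$, we see from Lemma \ref{Lemma: packing} that $\L^2\cap N$ is an approximate lattice in $N$.

Now fix a non-empty open $(\L^4\cap N)$-separated set $B_0\subset N$. For $\lambda\in\L$ the set $\lambda B_0\lambda^{-1}$ is $(\L^2\cap N)$-separated. So $\log\chi$ is bounded on $\L$. If $\chi$ were non-trivial, we could take a small neighbourhood $U$ of $e$ and an element $g$ with $\chi(g)$ so large that the sets $\chi(\L Ug^n)$, $n\ge0$, are pairwise disjoint. Then $\bigcup_nUg^n$ would be a $\L$-separated set of infinite measure. Hence $\chi=1$. Fixing $B=B_0$ in \eqref{Eq: Weil} shows that $p(\L)$ is an approximate lattice.
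\end{proof}

\subsection{Quasi-models}
A \emph{good model} of an approximate subgroup $\L$ is a homomorphism $f$ from $\langle\L\rangle$ to a locally compact group such that $f(\L)$ is relatively compact and $f^{-1}(U)\subset\L$ for some neighbourhood $U$ of the identity. An approximate subgroup commensurable with one that has a good model is a \emph{Meyer subset}. An approximate lattice is a Meyer subset if and only if it is commensurable with a model set \cite[Prop. 1.1]{Ma20}. Good models need not exist, but the following substitute always does. We state it in the form recorded in \cite[\S2]{Ma23a} and \cite[\S2]{Ma23b}.

\begin{theorem}[Hrushovski, {\cite[\S4--5]{Hr20}}]\label{Theorem: quasi-model}
Let $\L$ be an approximate subgroup of a group. There are a finite index subgroup $\Gamma_0\subset\langle\L\rangle$, a locally compact group $H$, a closed normal subgroup $V\subset H$ isomorphic to a Euclidean space on which $H$ acts by isometries, a closed ball $K\subset V$ about the identity, and a map $f:\Gamma_0\to H$ such that:
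\begin{enumerate}
\item $f(\gamma\delta)\in f(\gamma)f(\delta)K$ for all $\gamma,\delta\in\Gamma_0$;
\item $f^{-1}(WK)$ is commensurable with $\L$ for every relatively compact neighbourhood $W$ of the identity in $H$.
\end{enumerate}
\end{theorem}

The set $K$ is symmetric and commutes with every element of $H$ as a set. It follows from (1) that
\begin{equation}\label{Eq: inverse}
f(e)\in K\quad\text{and}\quad f(\gamma)^{-1}\in f(\gamma^{-1})K^2,
\end{equation}
and that the induced map $\bar f:\Gamma_0\to H/V$ is a homomorphism.

\begin{lemma}\label{Lemma: Lie quasi-model}
Let $\L$ be an approximate subgroup of a group. There are a subgroup $\Gamma\subset\langle\L\rangle$, a connected Lie group $H$, subsets $K\subset V\subset H$ as in Theorem \ref{Theorem: quasi-model}, and a map $f:\Gamma\to H$ such that:
\begin{enumerate}[label=(\roman*)]
\item $f(\gamma\delta)\in f(\gamma)f(\delta)K$ for all $\gamma,\delta\in\Gamma$, and $\bar f(\Gamma)$ is dense in $H/V$;
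\item $\L':=\L^2\cap\Gamma$ is commensurable with $\L$, and $f(\L')$ is relatively compact;
\item the preimage under $f$ of any compact set is covered by finitely many left-translates of $\L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{Theorem: quasi-model}. Property (iii) follows from (2). The set $\L^2\cap\Gamma_0$ is contained in $Ff^{-1}(WK)$ for a finite set $F\subset\Gamma_0$, so its image under $f$ is relatively compact. Replacing $H$ by the preimage of the closure of $\bar f(\Gamma_0)$, we may assume that $\bar f$ has dense image.

Choose an open subgroup $O\subset H$ and a compact normal subgroup $C$ of $O$ such that $O/C$ is a connected Lie group. Then $V\subset O$ and $V\cap C=\{e\}$. So $\Gamma:=f^{-1}(O)$ is a subgroup. Finitely many cosets of $O$ cover $f(\L^2\cap\Gamma_0)$, hence finitely many cosets of $\Gamma$ cover $\L$. The composition of $f|_\Gamma$ with the proper map $O\to O/C$ has the required properties.
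\end{proof}

\section{Discrete approximate subgroups and local solubility}\label{Section: solubility}

Throughout this section $\L$ is a uniformly discrete approximate subgroup of a second countable locally compact group $G$, and $\Gamma,H,V,K,f$ are given by Lemma \ref{Lemma: Lie quasi-model}. The group $\Gamma$ is countable. By (iii),
\begin{equation}\label{Eq: locally finite}
f^{-1}(B)\text{ is locally finite in $G$ for every compact set }B\subset H.
\end{equation}

Let $H_{sol}$ be the preimage in $H$ of the centre of $H/\Rad(H)$. It is a closed soluble normal subgroup that contains $V$. The quotient $J:=H/H_{sol}$ is a connected centre-free semi-simple Lie group. Let $S$ be the product of its non-compact simple factors, seen as a quotient of $J$. The kernel $A$ of $H\to S$ is soluble-by-compact, hence amenable. The map $f$ induces homomorphisms with dense image
$$\sigma:\Gamma\to J\qquad\text{and}\qquad\rho:\Gamma\to S,$$
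and $\rho(\L')$ is relatively compact. For $U\subset G\times S$ we write
$$\Gamma(U):=\{\gamma\in\Gamma:(\gamma,\rho(\gamma))\in U\}.$$

\subsection{Free subgroups near the identity}
We need the following standard consequence of amenability. It is contained in \cite[Prop. 5.9]{Ma20} and its proof.

\begin{lemma}\label{Lemma: mean}
Let $A$ be an amenable closed normal subgroup of a locally compact group $P$. There is a left-invariant finitely additive measure $m$, with values in $[0,\infty)$, on the Haar measurable subsets of $P$ whose image in $P/A$ is relatively compact. It vanishes on null sets and is positive on non-empty open $A$-invariant sets.
\end{lemma}

\begin{proposition}\label{Proposition: no free pair}
There is a neighbourhood $U_1$ of the identity in $G\times S$ such that no two elements of $\Gamma(U_1)$ freely generate a free group.
\end{proposition}

\begin{proof}
Let $P:=G\times H$ and regard $K\subset V\subset A$ as subsets of $P$. Then $P/A=G\times S$. Take $m$ as in Lemma \ref{Lemma: mean}. For $\gamma\in\Gamma$ write $\hat\gamma:=(\gamma,f(\gamma))\in P$, and for $E\subset\Gamma$ write $\hat E:=\{\hat\gamma:\gamma\in E\}$. By \eqref{Eq: inverse},
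\begin{equation}\label{Eq: hats}
\hat\gamma\hat\delta\in K\widehat{\gamma\delta},\qquad\hat\gamma^{-1}\in K^2\widehat{\gamma^{-1}},\qquad\hat\gamma^{-1}\hat\delta\in K^3\widehat{\gamma^{-1}\delta}.
\end{equation}
Fix a symmetric relatively compact open neighbourhood $U$ of the identity in $G\times S$, and let $\Omega$ be its preimage in $P$. Since $K$ is a Euclidean ball, there is a finite set $F\subset V$ with $K^7\subset FK$.

We first construct a substitute for a fundamental domain. By \eqref{Eq: locally finite} the set $\hat\Gamma$ is locally finite in $P$. So
$$Y_0:=\bigcup_{\gamma\ne e}K^5\hat\gamma\qquad\text{and}\qquad Y:=Y_0\cup Y_0^{-1}$$
are closed sets. They do not contain the identity, and $Y\subset K^7\hat\Gamma$. Choose an open neighbourhood $U_0$ of the identity in $P$ with $U_0U_0^{-1}\cap Y=\emptyset$, and cover $\Omega$ by countably many sets $U_0x_n$. Choose inductively a $\sigma$-compact subset $B_n$ of
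$$(\Omega\cap U_0x_n)\setminus Y(B_1\cup\dots\cup B_{n-1})$$
whose complement in this Borel set is null. Then $B:=\bigcup_nB_n$ is a $\sigma$-compact subset of $\Omega$, we have $BB^{-1}\cap Y=\emptyset$, and $\Omega\subset B\cup YB$ up to a null set.

The sets $K\hat\gamma B$, $\gamma\in\Gamma$, are pairwise disjoint. Indeed, if $k\hat\gamma b=k'\hat\delta b'$ with $k,k'\in K$ and $b,b'\in B$, then $bb'^{-1}\in K^5\widehat{\gamma^{-1}\delta}$ by \eqref{Eq: hats}, and so $\gamma=\delta$. Therefore
$$\nu(E):=m(K\hat EB)$$
defines a finitely additive measure on the subsets of $\Gamma(U^3)$, and $\nu(\Gamma(U^3))\le m(\Omega^4)$. Put $\Theta:=\Gamma(U^2)$. If $K^7\hat\gamma B$ meets $\Omega$, then $\hat\gamma\in\Omega^2$, which means that $\gamma\in\Theta$. So $\Omega\subset K^7\hat\Theta B\subset FK\hat\Theta B$ up to a null set, and
\begin{equation}\label{Eq: lower}
m(\Omega)\le|F|\,\nu(\Theta).
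\end{equation}
For $g\in\Gamma(U)$ and $E\subset\Theta$ we have $\hat gK\hat EB\subset K^2\widehat{gE}B\subset FK\widehat{gE}B$. Hence
\begin{equation}\label{Eq: quasi-invariance}
\nu(E)\le|F|\,\nu(gE).
\end{equation}

Suppose now that $g_1,\dots,g_n\in\Gamma(U)$ freely generate a free group $\Phi$. Choose representatives for $\Phi\backslash\Gamma$. Each $\gamma\in\Gamma$ is then the product of a reduced word $w(\gamma)\in\Phi$ and a representative. Let $E_j$ be the set of those $\gamma\in\Theta$ for which $w(\gamma)$ does not begin with $g_j^{-1}$. The sets $\Theta\setminus E_j$ are pairwise disjoint. So are the sets $g_jE_j\subset\Gamma(U^3)$, because $w(\gamma)$ begins with $g_j$ when $\gamma\in g_jE_j$. By \eqref{Eq: quasi-invariance},
$$(n-1)\nu(\Theta)\le\sum_j\nu(E_j)\le|F|\sum_j\nu(g_jE_j)\le|F|\,m(\Omega^4).$$
With \eqref{Eq: lower} this gives $n-1\le|F|^2m(\Omega^4)/m(\Omega)$.

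Fix an integer $n$ that violates this inequality, and a symmetric neighbourhood $U_1$ of the identity with $U_1^{2n+1}\subset U$. If $a,b\in\Gamma(U_1)$ freely generated a free group, then so would the $n$ elements $a^jba^{-j}\in\Gamma(U)$, $1\le j\le n$. This is impossible.
\end{proof}

\subsection{The semi-simple part near the identity}
We use two forms of the Tits alternative. First, a subgroup of $\GL_d(\R)$ that contains no non-abelian free subgroup is virtually soluble \cite[Thm. 1]{Tits72}. Second, there is an integer $\ell=\ell(d)$ with the following property \cite{Br}. If $X\subset\GL_d(\R)$ is finite, symmetric and contains the identity, then either $\langle X\rangle$ is virtually soluble or two elements of $X^\ell$ freely generate a free group.

\begin{proposition}\label{Proposition: locally trivial}
There is a neighbourhood $U_2$ of the identity in $G\times S$ such that $\Gamma(U_2)\subset\ker\sigma$.
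\end{proposition}

\begin{proof}
Embed $J$ in $\GL_d(\R)$ by its adjoint representation. For a neighbourhood $U$ of the identity in $G\times S$, let $Z(U)$ be the Zariski-closure of $\sigma(\langle\Gamma(U)\rangle)$.

Suppose that $U$ is symmetric and $U^\ell\subset U_1$. By Proposition \ref{Proposition: no free pair} and the second form of the Tits alternative, every finite subset of $\sigma(\Gamma(U))$ generates a virtually soluble group. By the first form, $\sigma(\langle\Gamma(U)\rangle)$ is virtually soluble, and hence so is $Z(U)$.

By the descending chain condition, $Z(U)$ is equal to a fixed group $Z$ for all sufficiently small $U$. Conjugation by $(\gamma,\rho(\gamma))$ takes small neighbourhoods of the identity to small neighbourhoods. So $\sigma(\Gamma)$ normalises $Z$, and by density so does $J$. The Lie algebra of $Z$ is thus a soluble ideal in the Lie algebra of $J$, and $Z$ is finite. Then $Z=\sigma(\langle\Gamma(U)\rangle)$ is a finite normal subgroup of the connected centre-free group $J$. So $Z$ is trivial.
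\end{proof}

\subsection{Proof of Theorem \ref{Theorem: discrete}}
Let $L$, $R$ and $R_1$ be the closures in $G$ of $\Gamma$, $\ker\rho$ and $\ker\sigma$. Then $R_1\subset R$ are closed normal subgroups of $L$.

\begin{proof}[Proof of (1).]
Let $M$ be the closure of the graph of $\rho$ in $L\times S$. It contains $R\times\{e\}$. Taking $U_2$ open in Proposition \ref{Proposition: locally trivial}, we find that $M\cap U_2\subset R_1\times\{e\}$. Hence $R_1\times\{e\}$ is open in $M$. In particular $R_1$ is open in $R$, and $M$ is the product of the graph of $\rho$ and $R\times\{e\}$. So $\Delta=M/(R\times\{e\})$ is a discrete subgroup of $L/R\times S$.

Both projections of $\Delta$ are dense. The projection to $S$ is injective because $\ker\rho\subset R$. The kernel of the projection to $L/R$ is a discrete subgroup of $S$ normalised by the dense subgroup $\rho(\Gamma)$. It is therefore central, and hence trivial.
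\end{proof}

\begin{proof}[Proof of (3).]
Let $X$ be the set of commutators of pairs of elements of $\ker\bar f$. The map $f$ sends $\ker\bar f$ into the abelian group $V$, so $f(X)\subset K^7$ by \eqref{Eq: inverse}. By \eqref{Eq: locally finite}, the set $X$ is closed and discrete in $G$. It is invariant under conjugation by $\Gamma$, hence by $L$. Put $Q:=\overline{\langle X\rangle}\subset R_1$.

The group $\ker\sigma/\ker\bar f$ embeds in the soluble group $H_{sol}/V$. So $\ker\sigma/\langle X\rangle$ is soluble, and therefore $R_1/Q$ is soluble. We saw above that $R_1$ is open in $R$.
\end{proof}

\begin{proof}[Proof of (2).]
Let $w_n$ be the $n$-th derived word, defined by $w_0(x)=x$ and $w_{n+1}=[w_n,w_n]$ in disjoint sets of variables. Choose $n$ such that $w_{n-1}$ is a law of $H_{sol}$. Then $w_n$ takes its values on $\ker\sigma$ in $X$. As $X$ is closed, the same holds on $R_1$. As $X$ is discrete, $w_n$ is trivial on some neighbourhood $U$ of the identity in $R_1$.

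Choose an open subgroup $O\subset R_1$ and a compact normal subgroup $C$ of $O$ such that $C\subset U$ and $O/C$ is a connected Lie group. The word $w_n$ is a law of $C$. It is trivial near the identity of $O/C$, so by analyticity it is a law of $O/C$. Hence $O$ is soluble. The group $\Gamma_O:=O\cap\ker\sigma$ is dense in $O$, and we claim that it is polycyclic.

Since $\Gamma_O$ is amenable, we can correct $f$ to a homomorphism on it. Write $V$ additively and let $\Gamma_O$ act on it through $\bar f$. The map $c(\gamma,\delta):=f(\gamma)f(\delta)f(\gamma\delta)^{-1}$ takes values in $K$ and satisfies
$$c(\gamma,\delta)+c(\gamma\delta,\varepsilon)=\gamma\cdot c(\delta,\varepsilon)+c(\gamma,\delta\varepsilon).$$
Let $v(\gamma)\in K$ be the average of $c(\gamma,\cdot)$ for a left-invariant mean on $\Gamma_O$. Averaging over $\varepsilon$ gives $c(\gamma,\delta)=v(\gamma)+\gamma\cdot v(\delta)-v(\gamma\delta)$. This says that $f'(\gamma):=v(\gamma)^{-1}f(\gamma)$ is a homomorphism from $\Gamma_O$ to $H_{sol}$.

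By \eqref{Eq: locally finite}, the homomorphism $\gamma\mapsto(\gamma C,f'(\gamma))$ from $\Gamma_O$ to $O/C\times H_{sol}$ has finite kernel and discrete image. Discrete subgroups of the connected soluble Lie group $O/C\times\Rad(H)$ are finitely generated \cite[Prop. 3.8]{Rag}. The group $H_{sol}/\Rad(H)$ is the centre of a connected semi-simple Lie group, so it is finitely generated and abelian. Thus every subgroup of the soluble group $\Gamma_O$ is finitely generated, and $\Gamma_O$ is polycyclic.
\end{proof}

\section{Arithmeticity}\label{Section: arithmeticity}

\subsection{Lattices and algebraic groups}
We list the classical results used in this section. In (F1)--(F3), $P$ is a connected Lie group.

\begin{enumerate}[label=(F\arabic*)]
\item If $\Theta$ is a lattice in $P$ and $B$ is the amenable radical of $P$, then $\Theta\cap B$ is a lattice in $B$. See \cite[Ch. VIII]{Rag} or \cite[Cor. 1.10]{Ma20}.
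\item Let $P$ be centre-free and semi-simple without compact factors. The co-volumes of its lattices are bounded away from $0$ (Kazhdan--Margulis). Every lattice of $P$ is commensurable with a product of irreducible lattices $\Theta_i\subset P_i$, where $P=\prod_iP_i$. See \cite[Ch. XI and Thm. 5.22]{Rag}.
\item Let $P$ be as in (F2) and let $\Theta\subset P$ be an irreducible lattice. Suppose that $P$ has rank at least $2$, or that $\Theta$ has infinite index in its commensurator. Then there are a number field $k$, an absolutely simple adjoint $k$-group $\bG$ and an isomorphism $P\simeq\prod_vG_v^+$, where $v$ runs through the archimedean places at which $G_v$ is non-compact. Under this isomorphism $\Theta$ is commensurable with $\bG(\cO_k)$, and its commensurator is $\bG(k)\cap P$. See \cite[Ch. IX]{Mar}.
\item If $G_v$ is non-compact, then $G_v^+$ is the image of the group of points of the simply connected cover. Every non-trivial subgroup of $G_v$ normalised by $G_v^+$ contains $G_v^+$, and so does every unbounded open subgroup. See \cite[Ch. I]{Mar} and \cite{Pra}.
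\item (Strong approximation.) Let $\tilde\bG$ be an absolutely almost simple simply connected group over a number field $k$. Let $\cW$ be a finite set of places, at one of which $\tilde\bG$ is non-compact. Then $\tilde\bG(k)$ is dense in the restricted product over the places outside $\cW$. See \cite[Thm. 7.12]{PR}.
\end{enumerate}

\subsection{Lattices in products}
The next proposition is a form of the adelic arithmeticity theorem of \cite{BFS}. The first factor is allowed to be arbitrary.

\begin{proposition}\label{Proposition: products}
Let $D_0$ be a second countable locally compact group, and let $S$ be a connected centre-free semi-simple Lie group without compact factors. Let $\Delta\subset D_0\times S$ be a lattice whose projections to both factors are injective with dense image. After replacing $D_0$ by an open subgroup $D_0'$ of finite index, and $\Delta$ by $\Delta\cap(D_0'\times S)$, there is a compact normal subgroup $C_0\subset D_0$ such that $(D_0/C_0,S,\Delta)$ is an arithmetic cut-and-project scheme.
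\end{proposition}

\begin{proof}
If $S$ is trivial, then so are $\Delta$ and $D_0$. We assume that it is not, and proceed in five steps.

\emph{Step 1: the Lie part of $D_0$.} Choose an open subgroup $O\subset D_0$ and a compact normal subgroup $C$ of $O$ such that $O/C$ is a connected Lie group. The group $\Delta_O:=\Delta\cap(O\times S)$ is a lattice in $O\times S$, so its image in $O/C\times S$ is a lattice. This image projects injectively to $S$, so it meets the amenable radical of $O/C$ trivially. By (F1) that radical is compact. Enlarging $C$, we may assume that $E:=O/C$ is centre-free and semi-simple without compact factors.

Let $D_0^\circ$ be the identity component of $D_0$. We have $O=D_0^\circ C$, and $C\cap D_0^\circ$ is the largest compact normal subgroup of $D_0^\circ$. So $D_0$ acts by conjugation on $E=D_0^\circ/(C\cap D_0^\circ)$. This gives a continuous homomorphism $\pi:D_0\to\Aut(E)$ that extends the projection $O\to E\subset\Aut(E)$. As $E$ has finite index in $\Aut(E)$, we may replace $D_0$ by $\pi^{-1}(E)$. Both projections of $\Delta$ remain dense.

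\emph{Step 2: the number fields.} We embed $\Delta$ in $E\times S$ by means of $\pi$. Then $\Delta_O$ is a lattice in $E\times S$. Since $O/D_0^\circ$ is compact and open in $D_0/D_0^\circ$, the group $O$ is commensurated by $D_0$. So $\Delta$ commensurates $\Delta_O$.

By (F2), we have $E\times S=\prod_iP_i$ and $\Delta_O$ is commensurable with a product of irreducible lattices $\Theta_i\subset P_i$. The projection of $\Delta$ to $P_i$ commensurates $\Theta_i$. Each $P_i$ contains a simple factor of $S$, because $\Delta_O$ projects injectively to $S$. If $P_i$ has rank $1$, then it is a factor of $S$, and the commensurator of $\Theta_i$ is dense. So (F3) applies to every $\Theta_i$.

We obtain groups $\bG_i$ over number fields $k_i$ such that $\Delta\subset\bG(k)$ and $\Delta_O$ is commensurable with $\bG(\cO)$. Moreover $S=\prod_{v\in\cW}G_v^+$ for a set $\cW$ of archimedean places that contains a place of each $k_i$. Let $\cV$ be the set of places outside $\cW$ at which $\Delta$ is unbounded. Its archimedean places correspond to the simple factors of $E$. Let $\cV_f$ be the set of its finite places and put
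$$A_f:={\prod_{v\in\cV_f}}'\,G_v.$$
Let $D$ be the closure of $\Delta$ in $E\times A_f$, which is an open subgroup of $\prod'_{v\in\cV}G_v$.

\emph{Step 3: $D$ contains $G_v^+$ for all $v\in\cV$.} Let $v\in\cV$ be a place of $k_i$, and let $\tilde\bG_i$ be the simply connected cover of $\bG_i$. Some finite index subgroup of $\tilde\bG_i(\cO_i)$ is mapped into $\Delta$. By (F5), the closure of this subgroup in the restricted product over the places outside $\cW$ is open. Hence $D$ contains an open subgroup of the factor $G_v$. The closure of $\Delta$ in $G_v$ is therefore open and unbounded, so it contains $G_v^+$ by (F4). This closure normalises $D\cap G_v$. By (F4) again, $G_v^+\subset D$.

\emph{Step 4: the map $\Delta\to A_f$ extends continuously to $D_0$.} Let $Y$ be the closure of $\Delta$ in $D_0\times A_f$. The open subgroup $Y\cap(O\times A_f)$ is the closure of $\Delta_O$, and $\Delta_O$ is relatively compact in $A_f$. So the projection of this subgroup to $O$ is proper with dense image. It follows that the projection $Y\to D_0$ is proper and surjective.

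Its kernel is a compact subgroup of $A_f$ normalised by $\Delta$. For $v\in\cV_f$, the projection of the kernel to $G_v$ is compact and normalised by $G_v^+$, so it is trivial by (F4). Thus $Y$ is the graph of a continuous homomorphism $\phi_f:D_0\to A_f$. Put $\phi:=(\pi,\phi_f):D_0\to E\times A_f$.

\emph{Step 5: $\phi$ is proper.} Let $A_c$ be a compact open subgroup of $A_f$. Put $\Delta_c:=\Delta\cap A_c$ and $\Theta_0:=\Delta_c\cap\Delta_O$. The group $\Theta_0$ has finite index in $\Delta_O$. The group $\Delta_c$ is bounded at each finite place, by the definition of $\cV_f$.

Let $\Theta$ be generated by $\Theta_0$ and finitely many elements of $\Delta_c$. It is bounded at every finite place and integral at all but finitely many of them. So $\Theta$ is commensurable with $\bG(\cO)$, and it is a lattice in $E\times S$ that contains $\Theta_0$. By (F2), the index $[\Theta:\Theta_0]$ is bounded independently of $\Theta$. Hence $\Theta_0$ has finite index in $\Delta_c$.

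The open subgroup $\phi_f^{-1}(A_c)$ is the closure of $\Delta_c$ in $D_0$, so it is covered by finitely many cosets of $O$. The map $\pi$ is proper on each of these cosets. Therefore $\phi$ is proper.

It follows that $C_0:=\ker\phi$ is compact and that $\phi$ induces an isomorphism $D_0/C_0\simeq D$. The image of $\Delta$ in $D\times S$ is a lattice. Finally, $\Delta\cap(C_0\times S)$ projects to a discrete subgroup of $S$ with dense normaliser, so it is trivial. Thus $\Delta$ projects injectively to $D$.
\end{proof}

\subsection{Proof of Theorem \ref{Theorem: main}}
Let $\Gamma,\L',\rho,L,R,\Delta$ be given by Theorem \ref{Theorem: discrete}. By Lemma \ref{Lemma: heredity}, the set $\L'$ is an approximate lattice in $G$ and in $L$.

We first show that $\Delta$ is a lattice in $L/R\times S$. Let $\bar\L$ be the image of $\L'$ in $L/R$. Since $\Delta$ is discrete and $\rho(\L'^2)$ is relatively compact, $\bar\L$ is uniformly discrete. By Lemma \ref{Lemma: heredity}(4), we have $L/R=\bar\L\mathcal F$ for a Borel set $\mathcal F$ of finite measure. Let $W$ be a compact neighbourhood of the identity in $S$, and take $(x,s)\in L/R\times S$. By density there is $\gamma\in\Gamma$ with $\rho(\gamma)^{-1}s\in W$. There is then $\lambda\in\L'$ with $\lambda^{-1}\gamma^{-1}x\in\mathcal F$. This shows that
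$$L/R\times S=\Delta\cdot\big(\mathcal F\times\overline{\rho(\L')}\,W\big).$$
So the discrete subgroup $\Delta$ has finite co-volume.

We may therefore apply Proposition \ref{Proposition: products} with $D_0=L/R$. This replaces $L$ by an open subgroup of finite index that contains $R$. We replace $\Gamma$ and $\L'$ by their intersections with this subgroup, which does not affect the conclusions of Theorem \ref{Theorem: discrete}. Let $N\subset L$ be the preimage of $C_0$. Then $N/R$ is compact, and $(L/N,S,\Delta)$ is an arithmetic cut-and-project scheme. By Lemma \ref{Lemma: heredity}(2), the group $L$ has finite co-volume in $G$.

Since $\rho(\L')$ is relatively compact, the image of $\L'$ in $L/N$ is contained in a model set of this scheme. In particular it is uniformly discrete. It is an approximate lattice by Lemma \ref{Lemma: heredity}(4), so it is commensurable with the model set by Lemma \ref{Lemma: heredity}(3). This proves (1).

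As $\Delta$ projects injectively to $L/N$, we have $\Gamma\cap N=\ker\rho\subset R$. Hence $\L'^2\cap N=\L'^2\cap R$, and this is an approximate lattice in $R$ by Lemma \ref{Lemma: heredity}(4). The rest of (2), and (3), are given by Theorem \ref{Theorem: discrete}.

Suppose finally that $R$ is discrete. Then the graph of $\rho$ is discrete in $L\times S$. Let $W\subset S$ be a symmetric compact neighbourhood of the identity that contains $\rho(\L')$. The approximate subgroup $\rho^{-1}(W)$ is uniformly discrete, contains $\L'$, and has $\rho$ as a good model. It is commensurable with $\L'$ by Lemma \ref{Lemma: heredity}(3). So $\L$ is a Meyer subset, and it is commensurable with a model set. If moreover $D$ is trivial, then $\Delta$ is trivial and $L=R$. In that case $L$ is a lattice, and it is commensurable with $\L'$ by Lemma \ref{Lemma: heredity}(3). \qed

\section{Approximate lattices in simple groups}\label{Section: simple}

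\subsection{A characterisation of simple algebraic groups}
The \emph{quasi-centre} of a topological group is the normal subgroup formed by the elements with open centraliser. We isolate the part of Theorem \ref{Theorem: simple} that does not use simplicity.

\begin{proposition}\label{Proposition: no radical}
Let $G$ be a second countable locally compact group with trivial quasi-centre. Suppose that $G$ has no non-trivial closed normal subgroup that is compact or soluble. If an approximate lattice $\L$ fills $G$, then there is an arithmetic cut-and-project scheme $(D,S,\Delta)$ and an isomorphism $G\simeq D$ under which $\L$ is commensurable with the model sets of the scheme.
\end{proposition}

\begin{proof}
Apply Theorem \ref{Theorem: main}. Since $\L$ fills $G$, we have $L=G$. An element of a discrete conjugation-invariant set has open centraliser, so $Q$ is trivial. Then $R_1$ is soluble, hence trivial. Then $R$ is a discrete normal subgroup, so it lies in the quasi-centre and is trivial. Then $N$ is compact, hence trivial.
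\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem: simple}.]
$(1)\Rightarrow(2)$. A non-discrete topologically simple locally compact group is not abelian, so $G$ is not soluble. It is not compact either, because a finite set does not fill $G$.

The quasi-centre of $G$ is trivial, see \cite{BEW}. We recall the argument. If $G$ is connected, the quasi-centre is the centre. Otherwise $G$ is totally disconnected and has a proper compact open subgroup $U$. If the quasi-centre were non-trivial, it would be dense, and $G$ would be generated by $U$ and finitely many elements with open centraliser. Some open normal subgroup of $U$ would commute with these elements. It would be normal in $G$, which is absurd.

So Proposition \ref{Proposition: no radical} applies to every approximate lattice that fills $G$. This gives the last assertion of the theorem, and $G\simeq D$. The set $\cV$ is not empty, and for $v\in\cV$ the group $G_v^+$ is a non-trivial closed normal subgroup of $D$. Hence $D=G_v^+$.

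$(2)\Rightarrow(1)$. Choose a number field $k$ with a place $v$ such that $k_v\simeq\mathbb K$, and with an archimedean place $w\ne v$. By \cite{BoHa} there is an absolutely simple adjoint $k$-group that is isomorphic to $\bG$ at $v$ and split at $w$. Let $\cW$ be the set of archimedean places other than $v$ at which it is non-compact, and put $S:=\prod_{u\in\cW}G_u^+$. Let $\Delta$ be the group of $k$-points that are integral at all finite places other than $v$ and lie in $G\times S$. It is a lattice in $G\times S$ \cite[Thm. 5.7]{PR}. Its projections are injective, and they are dense by (F4) and (F5).

Let $\L\subset\Delta$ be the model set with window $W$. Suppose that finitely many cosets of a closed subgroup $L\subset G$ cover $\L$. Then finitely many cosets of $\Gamma:=\Delta\cap L$ cover $\L$. The image of $\L$ in $S$ is dense in the interior of $W$, so the closure of $\Gamma$ in $S$ is open. As $S$ is connected, $\Gamma$ is dense in $S$. It follows that $\Delta=\L\Gamma$. So $\Gamma$ has finite index in $\Delta$, and $L$ has finite index in $G$. By simplicity $L=G$. Thus $\L$ fills $G$.
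\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary: Neretin}.]
Neretin's group $G$ is non-discrete, second countable, totally disconnected, compactly generated and simple, see \cite{BCGM,Kap}. Zheng \cite{Zheng} proved that every conjugation-invariant probability measure on the space of closed subgroups of $G$ is supported on $\{\{e\},G\}$. In particular $G$ has no proper closed subgroup of finite co-volume.

Let $\L\subset G$ be an approximate lattice. If finitely many cosets of a closed subgroup $L$ cover $\L$, then $L$ contains the approximate lattice $\L^2\cap L$. So $L=G$ by Lemma \ref{Lemma: heredity}(2). Hence $\L$ fills $G$, and Theorem \ref{Theorem: simple} shows that $G$ is a $p$-adic Lie group. Such a group has a torsion-free open subgroup. But every neighbourhood of the identity in $G$ contains a tree automorphism of order $2$, a contradiction.
\end{proof}

\subsection{An approximate lattice of a tree without a good model}
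The example combines a group of the type introduced by Leary and Minasyan \cite{LM} with a split quasi-cocycle in the sense of Rolli \cite{Rolli}. Twisting by a quasi-cocycle is the mechanism behind the linear examples of \cite{Hr20,Ma23a}. The point here is that the twist is made inside a subgroup that is soluble only locally.

\begin{proof}[Proof of Theorem \ref{Theorem: tree}.]
Put $\omega:=(2+i)/(2-i)$, a complex number of modulus $1$. Let $\Gamma$ be the multiple HNN extension of the additive group $\Z[i]$ with stable letters $t,a,b$, in which $a$ and $b$ commute with $\Z[i]$, and
$$txt^{-1}=\omega x\quad\text{for all }x\in(2-i)\Z[i].$$
Its Bass--Serre tree $T$ is regular of degree $5+5+2+2=14$. The action on $T$ is vertex-transitive, and $\Z[i]$ is the stabiliser of a vertex $o$. An element of the kernel of the action is an element of $\Z[i]$ divisible by every power of $2-i$. So the action is faithful, and we regard $\Gamma$ as a subgroup of $\Aut(T)$.

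Let $\Gamma$ act on $\C$ by isometries, with $\Z[i]$ acting by translations, $t$ by multiplication by $\omega$, and $a,b$ trivially. Write this action as $\gamma\cdot z=u(\gamma)z+\beta(\gamma)$. Then $\beta(\gamma\delta)=\beta(\gamma)+u(\gamma)\beta(\delta)$.

Let $F_2:=\langle a,b\rangle$. For $g\in F_2$, let $\varphi(g)$ be the number of occurrences of $ab$ in the reduced word $g$, minus the number of occurrences of $(ab)^{-1}$. Then $\varphi(g^{-1})=-\varphi(g)$ and $|\varphi(gh)-\varphi(g)-\varphi(h)|\le3$. Killing $\Z[i]$ gives a homomorphism $\Gamma\to F_2*\langle t\rangle$. If the image of $\gamma$ has normal form $g_0t^{n_1}g_1\cdots t^{n_s}g_s$ with $g_j\in F_2$, put
$$c(\gamma):=\beta(\gamma)+\sum_{j=0}^s\omega^{n_1+\dots+n_j}\varphi(g_j).$$
When two normal forms are multiplied, the syllables that cancel contribute opposite terms to these sums, and at most one pair of syllables merges. Hence, for $\gamma,\delta\in\Gamma$ and $x\in\Z[i]$,
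$$|c(\gamma\delta)-c(\gamma)-u(\gamma)c(\delta)|\le3,\qquad|c(\gamma^{-1})|=|c(\gamma)|,\qquad c(\gamma x)=c(\gamma)+u(\gamma)x.$$

Define $\L:=\{\gamma\in\Gamma:|c(\gamma)|\le6\}$. This set is symmetric and contains $e$, and $|c|\le15$ on $\L^2$. For every $\gamma\in\Gamma$ there is $x\in\Z[i]$ with $|c(\gamma x)|\le1$, and then $|x|\le|c(\gamma)|+1$. So $\Gamma=\L\,\Z[i]$, and $\L^2\subset\L F$ where $F:=\{x\in\Z[i]:|x|\le16\}$. Thus $\L$ is an approximate subgroup.

The stabiliser $U$ of $o$ in $\Aut(T)$ is compact and open. The set $\L^2\cap U$ is contained in $F$, so $\L$ is uniformly discrete. We also have $\L U=\Gamma U=\Aut(T)$. So $\L$ is a uniform approximate lattice in $\Aut(T)$.

Suppose that $\L$ is commensurable with an approximate subgroup $\Xi$ that has a good model. Restricting the model shows that $\Xi^2\cap F_2$ has a good model. So $\L^2\cap F_2$ is a Meyer subset. Now $c=\varphi$ on $F_2$, and therefore
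$$\{g\in F_2:|\varphi(g)|\le6\}\subset\L^2\cap F_2\subset\{g\in F_2:|\varphi(g)|\le15\}.$$
The two outer sets are commensurable by \cite[Lem. 3.10]{Ma20}, and the first is not a Meyer subset by \cite[Thm. 1.3]{Ma20}. This contradiction shows that $\L$ is not a Meyer subset. So it is not commensurable with a model set. The same holds for the intersection of $\L^2$ with the simple subgroup of index $2$ in $\Aut(T)$, since this intersection is commensurable with $\L$.
\end{proof}

\end{document}
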